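# Logarithmic Roughness at the KPZ Roughening Transition beyond Perturbation Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyse the roughening transition of the KPZ equation in dimension $2+\varepsilon$ without truncating the perturbation series. The dimension is realized as the spectral dimension of a fractional Laplacian $(-\Delta)^{\alpha/2}$ on $\mathbb Z$ or $\mathbb Z^2$. For all small $\varepsilon>0$ we prove that the critical height is logarithmically correlated and asymptotically Gaussian. Hence $\chi=0$, and $z$ equals its free value $\alpha$ exactly. The height variance is $[\frac\varepsilon2-\frac32\kappa\varepsilon^2+O(\varepsilon^{12/5})]\ln t$, with $\kappa=\ln\frac43$ on $\mathbb Z^2$ and $\kappa=\frac12$ on $\mathbb Z$.

## I. Introduction

Above two dimensions, the Kardar-Parisi-Zhang equation [1]

$$\partial_t h=\nu\nabla^2h+\frac\lambda2(\nabla h)^2+\eta \tag{1}$$

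with white noise $\eta$ has a smooth phase at weak coupling and a rough phase at strong coupling. The transition between them is usually studied by expanding in $\varepsilon=d-2$.

Wiese [2] settled a disagreement between three 2-loop calculations and obtained $\chi=O(\varepsilon^3)$ and $z=2+O(\varepsilon^3)$. The values $\chi=0$, $z=2$ agree with a scaling argument [3] and hold to all orders of the formal expansion [4,5]. Logarithmic growth of the width at the transition is predicted by the 1-loop renormalization group [6]. None of these arguments controls the remainder of the expansion. This is a real concern, since three-replica bound states change the picture at finite $\varepsilon$ [7].

Rigorous work covers the two sides of this problem. For the nearest-neighbour directed polymer in $d\ge3$, Junk and Lacoin showed that the critical point still belongs to the weak-disorder phase [8,9]. In the critical window of $d=2$, Gu and Tsai found Gaussian fluctuations with variance of order $\ln\ln$ of the scale [10], and the height field has since been constructed [11]. There the effective coupling vanishes on small scales. At the fixed point in $2+\varepsilon$ dimensions it is the same on every scale, and we know of no rigorous result on the height fluctuations.

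To give $2+\varepsilon$ a meaning outside perturbation theory we use a long-range kinetic term, as is customary for spin systems [12]. Let $d\in\{1,2\}$, and let $L=-(-\Delta)^{\alpha/2}$ be the fractional power of the lattice Laplacian on $\mathbb Z^d$, with

$$\frac{2d}\alpha=2+\varepsilon .$$

Write $p_t$ for its heat kernel and $L(y)$ for its jump rates. With independent Brownian motions $\omega_t(x)$, consider the Itô equation

$$du=Lu\,dt+\beta u\,d\omega_t(x),\qquad u(0,x)=1 .$$

The height $h=\ln u$ obeys

$$dh(x)=\Big[\sum_{y\neq0}L(y)\big(e^{h(x+y)-h(x)}-1\big)-\frac{\beta^2}2\Big]dt+\beta\,d\omega_t(x).\tag{2}$$

This is the Cole-Hopf lattice version of (1). Its linear part has dynamic exponent $\alpha$, which takes the place of $2$. The perturbative fixed point corresponds to the two-replica threshold [4]

$$\beta_*^{-2}=\int_0^\infty p_{2t}(0)\,dt .$$

**Theorem.** *There is $\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$. In (i)–(iii), $\beta=\beta_*$ and $\sigma^2(t)=\operatorname{Var}h(t,0)$.*

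*(i) Let $\kappa=\ln\frac43$ for $d=2$ and $\kappa=\frac12$ for $d=1$. For $t\ge t_0(\varepsilon)$, with absolute constants in the error terms,*

$$\begin{aligned}
\mathbb Eh&=\big[-\tfrac14\varepsilon+\tfrac12\kappa\varepsilon^2+O(\varepsilon^{12/5})\big]\ln t,\\
\sigma^2(t)&=\big[\tfrac12\varepsilon-\tfrac32\kappa\varepsilon^2+O(\varepsilon^{12/5})\big]\ln t,\\
\mathbb E(h-\mathbb Eh)^3&=\big[\tfrac32\kappa\varepsilon^2+O(\varepsilon^{12/5})\big]\ln t .
\end{aligned}$$

*(ii) Uniformly in $t$ and $x$,*

$$\mathbb E\big[h(t,x)-h(t,0)\big]^2=2\sigma^2\big(\min\{t,|x|^\alpha\}\big)+O(1).$$

*(iii) As $t\to\infty$, $(h(t,0)-\mathbb Eh)/\sigma(t)$ converges in law to a standard Gaussian. More generally, for finitely many points $x_i(t)$, the vector with entries $(h(t,x_i)-\mathbb Eh)/\sqrt{\ln t}$ converges to a Gaussian along every sequence on which its covariance converges.*

*(iv) The coupling $\beta_*$ is the transition point. For $\beta<\beta_*$, $h(t,0)$ converges in law to a finite variable. For $\beta\ge\beta_*$, it tends to $-\infty$ in probability.*

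Statements (i) and (ii) give Family-Vicsek scaling with $\chi=0$ and $z=\alpha$ at fixed $\varepsilon$, including the logarithm. Statement (iv) identifies the point we study. For discrete-time polymers, a gap between the transition and the two-replica threshold is proved in [8] for $\varepsilon>1$ and expected there for all $\varepsilon>0$. By (iv), model (2) has no such gap at small $\varepsilon$.

Several ingredients come from earlier work. We group replica diagrams into blocks as in [13,14]. Decomposition over geometric time scales is used in [10,11]. The diagram which produces $\kappa$ is known from 2-loop calculations for integer numbers of repelling walkers [15,16], from which (i) could be guessed by a replica continuation. We use no such continuation.

Section II collects elementary facts. Section III bounds the replica diagrams, and Section IV the lower tail of the height. Section V contains the main step: the memory of a time scale decays exponentially in the number of scales that follow it. Sections VI and VII derive the theorem.

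## II. Some elementary properties of the heat kernel and of two replicas

Put $a=\varepsilon/2$, so that $d/\alpha=1+a$. Put $\theta=1/8$ and $\bar t=1+t$. We take $a$ small and $\beta=\beta_*$. Constants $C,c>0$ do not depend on $a$.

The walk $X$ generated by $L$ satisfies

$$p_t(x)\le C(\bar t+|x|^\alpha)^{-1-a},\qquad p_t(0)\ge c\,\bar t^{\,-1-a},\qquad P\Big(\sup_{r\le t}|X_r|>R\Big)\le \frac{Ct}{R^\alpha},\tag{3}$$

$$|\partial_tp_t(x)|\le Ct^{-2-a},\qquad |p_t(x+z)-p_t(x)|\le C|z|\,t^{-1-a-1/\alpha},\tag{4}$$

$$\|p_t(\cdot+z)-p_t\|_1\le C|z|\,t^{-1/\alpha},\qquad L(y)\ge c\,a\,|y|^{-d-\alpha}\quad(y\ne0).\tag{5}$$

The symbol of $-L$ is uniformly comparable with $|k|^\alpha$. This gives the bounds in $t$ alone, Eq. (4), and, with Lévy's maximal inequality, the exit estimate. For the rest, write $X$ as the nearest-neighbour walk, with kernel $q_s$, time-changed by an $\alpha/2$-stable subordinator. Then use $q_s(x)\le C|x|^{-d}$, $\|q_s(\cdot+z)-q_s\|_1\le C|z|s^{-1/2}$, and $q_s(x)\ge cs^{-d/2}$ for $s\ge|x|^2\geq1$.

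From (3) we get, for $0\le\gamma\le\frac12$,

$$\sum_yp_t(y)|y|^{\alpha\gamma}\le Ct^\gamma,\qquad \sum_yp_t(y)(1+|y-z|^\alpha)^{-\gamma}\le C\,\bar t^{\,-\gamma}.\tag{6}$$

Let $Z_{s,t}$ be the propagator of the equation for $u$, given by the Feynman-Kac formula. For a measure $\mu$, let $W_{s,t}[\mu]$ be the total mass of $Z_{s,t}\mu$. Define

$$W^s_t(x)=W_{s,t}[p_s(\cdot-x)]\quad(t\ge s),\qquad W^s_t(x)=1\quad(t\le s).$$

This is the partition function of a polymer which starts at $x$ at time $0$ and feels the noise only during $[s,t]$. We omit $x$ when $x=0$. By time reversal, the field $h(t,\cdot)$ has the law of $\ln W^0_t(\cdot)$.

Moments are given by

$$\mathbb E\,Z_{0,t}^{\otimes n}=e^{tH},\qquad H=H_0+\beta^2\sum_{i<j}\delta_{x_i,x_j},\qquad H_0=\sum_iL_i .$$

At $\beta_*$, the function $f(t)=\beta^2p_{2t}(0)$ is a probability density. By (3), $\beta^2\asymp a$, and the tail $Q(t)=\int_t^\infty f$ is comparable with $\bar t^{\,-a}$. The second moment is the renewal function of $f$:

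$$\Phi(t):=\mathbb E(W^0_t)^2=\sum_{k\ge0}f^{*k}([0,t])\le\frac1{Q(t)}\le C\,\bar t^{\,a}.$$

Consequently

$$\operatorname{Cov}\big(W^0_t(x),W^0_t(y)\big)=\beta^2\!\int_0^tp_{2r}(x-y)\,\Phi(t-r)\,dr\le\frac{Ca\,t^\theta}{(1+|x-y|^\alpha)^\theta}.\tag{7}$$

In terms of the energy $\mathcal E(\mu)=\sum\mu(x)\mu(y)(1+|x-y|^\alpha)^{-\theta}$, this reads

$$\operatorname{Var}W_{0,t}[\mu]\le Ca\,t^\theta\,\mathcal E(\mu).\tag{8}$$

Finally, fix $q=1/100$. For positive random variables $W,W'$ and $p\ge1$,

$$\mathbb E|\ln W-\ln W'|^p\le C_p\,\big(\mathbb E|W-W'|\big)^{q/4}\big(\mathbb EW^{-q/2}+\mathbb EW'^{-q/2}\big)^{1/2}.\tag{9}$$

This follows from $\ln(1+s)\le s^\gamma/\gamma$ with $\gamma=q/(4p)$, the Cauchy-Schwarz inequality and Jensen's inequality.

## III. Analysis of the replica diagrams

Expand $e^{tH}$ in powers of $\beta^2$. Each term is a time-ordered sequence of pair collisions, and each replica moves between its collisions with one heat kernel. All terms are positive. A *block* is a maximal run of consecutive collisions of the same pair. The sum of all diagrams with at least one block is $\mathcal D_t=e^{tH}-e^{tH_0}$.

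For $T\ge1$ and $2\le n\le6$, introduce the weights

$$A_T=1+\sum_i\Big(\frac{|x_i|^\alpha}T\Big)^\theta,\qquad B_T=1+\sum_{i<j}\Big(\frac T{1+|x_i-x_j|^\alpha}\Big)^\theta,\qquad V_T=A_TB_T .$$

**Lemma 1.** *(a) We have*

$$\frac2T\int_{T/2}^T\mathcal D_tV_T\,dt\le Ca\,V_T,$$

*and the same holds with $B_T$ in place of $V_T$.*

*(b) Fix $\delta\in(0,\theta]$ and let $a\le a_0(\delta)$. For $k\le3$, the diagrams with at least $k$ blocks contribute at most $C_\delta\,a^k(\bar t/\bar s)^\delta$ to $\mathbb E(W^s_t)^n$.*

*Proof.* The function $w(y)=1+(|y|^\alpha/T)^\theta$ is submultiplicative. The final weight $A_T$ can therefore be replaced by $nA_T$ at the initial points, provided every heat kernel is replaced by $\tilde p=wp$. For the statements without $A_T$, omit $w$ in what follows.

For $s\le T$, Eqs. (3) and (6) give

$$\sum_y\tilde p_s(y)\le C,\qquad\tilde p_s(y)\le C\big(\bar s+\min\{|y|^\alpha,T\}\big)^{-1-a},\tag{10}$$

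as well as

$$\tilde f(s):=\beta^2\sum_y\tilde p_s(y)^2\le f(s)+Ca\,\bar s^{\,-1-a}(s/T)^\theta .$$

Hence $1-\int_0^v\tilde f\ge Q(v)-Ca\,\bar v^{-a}\ge c\,\bar v^{-a}$ for $v\le T$. Summed over its displacement, a block of duration $v$ has weight $\tilde U(dv)=\beta^2\sum_k\tilde f^{*k}(dv)$. Thus

$$\tilde U([0,v])\le Ca\,\bar v^{\,a}\quad(v\le T),\qquad\int_{[0,T]}\frac{\tilde U(dv)}{(R+v)^{1+a}}\le\frac{Ca}R\quad(R\ge1),\tag{11}$$

where the second bound follows from the first by dyadic summation.

Consider a diagram with $k$ blocks. Let $v_r$ be the duration of block $r$, and $u_r$ the gap before it. We sum over positions backwards in time.

- The final positions give a factor $C$. If the final weight $B_T$ is present, (6) gives instead $C(T/(t-t_e))^\theta$, where $t_e$ is the end of the last block. Its average over $t$ is at most $C$.
- For $r\ge2$, one replica of block $r$ does not belong to block $r-1$. It has been free for a time at least $u_{r-1}+v_{r-1}+u_r$. By (10), the starting point of block $r$ gives $C(1+u_{r-1}+v_{r-1}+u_r)^{-1-a}$.
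- If the first block involves replicas $i$ and $j$, its starting point gives $C(\rho+u_1)^{-1-a}$, where $\rho=\min\{T,1+|x_i-x_j|^\alpha\}$.

Integrating the durations with (11), we bound the diagram by

$$(Ca)^k\,T^a\int_{[0,T]^k}\frac{du_1\cdots du_k}{(\rho+u_1)^{1+a}}\prod_{r=2}^k\frac1{u_{r-1}+u_r}.$$

Take $a\le\delta/2$ and insert $1\le(T/u_k)^{\delta-a}$. Now apply repeatedly

$$\int_0^\infty\frac{u'^{-\gamma}\,du'}{u+u'}=\frac\pi{\sin\pi\gamma}\,u^{-\gamma},\qquad\gamma=\delta-a .$$

The diagram is at most $(C_\delta a)^k(T/\rho)^\delta$. There are at most $15^k$ sequences of pairs, so the sum over $k$ converges for small $a$.

The choice $\delta=\theta$ gives (a). For (b), take $T=\bar t$ and average the initial points over $p_s^{\otimes n}$ using (6). ∎

## IV. Analysis of the lower tail

To pass to logarithms we need negative moments. We first treat a single scale, using the long jumps to create many independent routes.

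**Lemma 2.** *Let $\mu$ be a probability measure with $t^\theta\mathcal E(\mu)\le K$, where $K\ge1$. Then $\mathbb P(W_{0,t}[\mu]\le z)\le CKz^{1/30}$ for all $z>0$.*

*Proof.* For $t\le1$, Jensen's inequality bounds $\ln W_{0,t}[\mu]$ from below by a Gaussian variable with bounded mean and variance, which suffices.

Let $t\ge1$. Choose an integer $\ell\asymp t^{1/\alpha}$ such that the walk travels a distance $\ell$ before time $t$ with probability at most $\frac12$. Cut space into slabs of width $3\ell$, normal to the first axis, and colour them periodically with $0,\dots,N$. Let $S_j$ be the union of the slabs of colour $j$, and $S_j^\circ$ the union of their middle thirds. After a translation, the restriction $\mu^\circ$ of $\mu$ to $S_0^\circ$ has mass $m\ge1/(6N)$.

Let $m_r$ be the mass at time $r$ of the paths from $\mu^\circ$ which have stayed in $S_0$. Put $t_1=tN^{-3/\theta}$. By (8), the martingale $W_{0,r}[\mu^\circ]$ has variance at most $CKN^{-3}$ at $r=t_1$. The difference $W_{0,r}[\mu^\circ]-m_r$ is a nonnegative submartingale, with mean at most $Cm\,t_1/t$ at that time. Doob's inequalities give

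$$\mathbb P\Big(\inf_{r\le t_1}m_r<\frac m2\Big)\le\frac{CK}N .$$

For $x\in S_0$ and $j\ge1$, choose a cube of side $\ell$ in $S_j^\circ$ within distance $CN\ell$ of $x$. Keep the paths which first leave $S_0$ before time $t_1$, do so by jumping from some $x$ into its cube, and then remain in $S_j$. By (5), we may lower the rate of this jump to $L_*=ca(N\ell)^{-d-\alpha}$. Call the resulting weight $Y_j$. Then $Y_j\le W_{0,t}[\mu]$.

Given the noise in $S_0$, the $Y_j$ are independent. Put $R=L_*\ell^d\int_0^{t_1}m_r\,dr$. The conditional mean of $Y_j$ is at least $R/2$. The uniform measure on a cube has energy at most $Ct^{-\theta}$, so by (8) and Minkowski's inequality the conditional $L^2$ norm of $Y_j$ is at most $CR$. By the Paley-Zygmund inequality, each $Y_j$ exceeds $R/4$ with conditional probability at least $c$.

If $\inf_{r\le t_1}m_r\ge m/2$, then $R\ge caN^{-29}$. Therefore

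$$\mathbb P\big(W_{0,t}[\mu]<caN^{-29}\big)\le CK/N+(1-c)^N,$$

and hence $\mathbb P(W_{0,t}[\mu]\le z)\le CK(z/a)^{1/29}$. For $z\le\frac12$, Eq. (8) also gives the bound $CKa$. The smaller of the two is at most $CKz^{1/30}$. ∎

**Proposition 3.** *For every $\zeta>0$, all $a\le a_0(\zeta)$ and all $s\le t$,*

$$\mathbb E(W^s_t)^{-q}\le C(\bar t/\bar s)^\zeta .$$

*Proof.* Fix $t$ and put $e(\mu)=\mathcal E(\mu)+\bar t^{\,-\theta}$. We follow the normalized endpoint distribution in steps adapted to its concentration, starting from $p_s$ at time $s$.

Given the current distribution $\mu$, put $T=b\,e(\mu)^{-1/\theta}$. The constant $b\ge2^{1/\theta}$ is chosen below, and $T\ge1$. If the remaining time is at most $T$, make one last step up to time $t$. Otherwise make a step whose duration is uniform on $[T/2,T]$, independently of the noise. The number of steps is bounded.

Let $W$ be the factor by which a step multiplies the mass, and $\mu'$ the new distribution. Lemma 2 and Eq. (8) apply to every step with $K=b^\theta$. Since $3q<1/30$, they show that $\mathbb EW^{-3q}\to1$ as $a\to0$, uniformly in $\mu$ and in the duration.

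In a step other than the last we have $T\le\bar t$, so

$$W^2e(\mu')\le T^{-\theta}\big\langle(Z\mu)^{\otimes2},B_T\big\rangle .$$

For $aK\le1$, Eq. (6) and Lemma 1(a) give

$$\mathbb E\big[W^2e(\mu')\big]\le CT^{-\theta}=Cb^{-\theta}e(\mu).$$

Choose $b$ such that $Cb^{-\theta}\le\frac12$. Put $\gamma=\min\{\zeta/\theta,q/2\}$, and take $a$ so small that $\mathbb EW^{-3q}\le2^\gamma$. Since $(q+2\gamma)/(1-\gamma)\le3q$, Hölder's inequality yields

$$\mathbb E\big[W^{-q}e(\mu')^\gamma\big]\le\Big(\frac{e(\mu)}2\Big)^\gamma\Big(\mathbb EW^{-\frac{q+2\gamma}{1-\gamma}}\Big)^{1-\gamma}\le e(\mu)^\gamma .$$

Thus $(\text{mass})^{-q}e^\gamma$ is a supermartingale until the last step, which costs at most a factor $2$. Now $e\ge\bar t^{\,-\theta}$ always, and $e(p_s)\le C\bar s^{\,-\theta}$ by (6). The claim follows. ∎

From now on we fix $\zeta=\theta q/16$.

## V. Analysis of the memory between scales

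Let $T_m=2^m-1$. Switching off the noise one scale at a time gives the finite sum

$$\ln W^0_t(x)=\sum_{m\ge0}\xi_m(t,x),\qquad\xi_m(t,x)=\ln W^{T_m}_t(x)-\ln W^{T_{m+1}}_t(x).\tag{12}$$

The term $\xi_m(t,x)$ depends only on the noise during $[T_m,t]$. We show that the noise long after $T_m$ hardly affects it.

**Proposition 4.** *For $p\ge1$ and $t'\ge t\ge T_m$,*

$$\|\xi_m(t')-\xi_m(t)\|_p\le C_p\,(2^m/\bar t)^{c/p}.$$

*In particular, $\|\xi_m(t)\|_p\le C_p$.*

The proof uses two ideas from other settings. We follow the exterior product of two solutions, as for products of random matrices [17], and we contract it in a weighted total-variation norm [18].

*Proof.* For a signed measure $F$ on $(\mathbb Z^d)^4$, put $\|F\|_T=\sum_x|F(x)|V_T(x)$.

*Step 1: contraction at zero mass.* Let $R=bT$ and $r\in[R/2,R]$. By (6) and the Cauchy-Schwarz inequality, $e^{rH_0}V_R^2\le CA_R^2$. Together with (5), this gives

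$$\big\|e^{rH_0}(x,\cdot)-e^{rH_0}(0,\cdot)\big\|_R\le C\min\Big\{1,\sum_i\frac{|x_i|}{R^{1/\alpha}}\Big\}^{1/2}A_R(x)\le C\big(A_R(x)-1\big)\le Cb^{-\theta}V_T(x).$$

For the middle inequality, distinguish $A_R\ge2$ from $A_R<2$ and use $1/(2\alpha)\ge\theta$.

If $F$ has total mass zero, it follows that $\|e^{rH_0}F\|_R\le Cb^{-\theta}\|F\|_T$. Since $V_R\le b^\theta V_T$, Lemma 1(a) provides an $r\in[R/2,R]$ with $\|\mathcal D_rF\|_R\le Cab^\theta\|F\|_T$. Fix $b$ large, and then take $a$ small. For this $r$,

$$\|e^{rH}F\|_{bT}\le b^{-\theta/2}\|F\|_T.\tag{13}$$

*Step 2: the exterior product.* For $r\ge T_{m+1}$, let $\mu_r=Z_{T_m,r}\,p_{T_m}$ and $\mu'_r=Z_{T_{m+1},r}\,p_{T_{m+1}}$. Define

$$\Omega_r=\mu_r\otimes\mu'_r-\mu'_r\otimes\mu_r,\qquad F_r=\mathbb E\,\Omega_r\otimes\Omega_r .$$

The measure $F_r$ evolves by $e^{rH}$. By antisymmetry, its total mass is zero at all times.

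Switching off noise lowers every replica weight, so $|F_r|\le4\,e^{(r-T_m)H}p_{T_m}^{\otimes4}$. Put $R_0=2^{m+1}$. By (6) and Lemma 1(a), there is a time $r_0\in T_m+[R_0/2,R_0]$ with $\|F_{r_0}\|_{R_0}\le C$. Iterating (13) gives deterministic times $r_0<r_1<\dots$ such that

$$\bar r_j\asymp R_j:=b^jR_0,\qquad\|F_{r_j}\|_{R_j}\le Cb^{-j\theta/2}.$$

*Step 3: passing to logarithms.* Let $t\ge r_0$, let $r=r_j$ be the last of these times not exceeding $t$, and put $\Lambda=\bar t/2^m\asymp b^j$. For $t'\in[r,2\bar t\,]$, consider

$$\Delta=W^{T_m}_{t'}W^{T_{m+1}}_r-W^{T_{m+1}}_{t'}W^{T_m}_r=\sum_{x_1,x_2}\Omega_r(x_1,x_2)\,W_{r,t'}[\delta_{x_1}].$$

The noise after time $r$ is independent of $\Omega_r$. By (7),

$$\mathbb E\Delta^2\le C\sum_x|F_r(x)|\,B_{R_j}(x)\le C\Lambda^{-\theta/2}.$$

Apply (9) to the two products in $\Delta$. By Proposition 3 and the Cauchy-Schwarz inequality, each has a moment of order $-q/2$ bounded by $C\Lambda^\zeta$. Therefore

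$$\mathbb E|\xi_m(t')-\xi_m(r)|^p\le C_p\Lambda^{-\theta q/16+\zeta/2}=C_p\Lambda^{-\theta q/32}.$$

This proves the claim for $t\ge r_0$ and $\bar t'\le2\bar t$. For $t<r_0$ and $\bar t'\le 2\bar t$, all the logarithms involved are bounded in $L^p$ by Proposition 3 and $\mathbb EW=1$. A sum over dyadic time steps gives the general case. ∎

In particular,

$$\big\|\xi_m(t,x)-\xi_m(\min\{t,T_{m+j}\},x)\big\|_p\le C_p2^{-cj/p},\tag{14}$$

and the truncated variable is independent of all $\xi_{m'}$ with $m'\ge m+j$.

Consider a joint cumulant of two or three of the $\xi$'s. Truncate the variables below the largest gap between the indices. The cumulant then vanishes by independence. Hence, for any base points,

$$\big|\operatorname{cum}(\xi_{m_1},\dots,\xi_{m_k})\big|\le C\,2^{-c(\max m_i-\min m_i)},\qquad k\le3.\tag{15}$$

## VI. Analysis of the amplitudes at 2-loop order

### Reduction to integer moments

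Let $\mathcal C_k(s,t)$ be the $k$-th cumulant of $\ln W^s_t$, for $k\le3$. Then

$$\mathcal C_k(0,t)=\sum_m\big[\mathcal C_k(T_m,t)-\mathcal C_k(T_{m+1},t)\big].\tag{16}$$

The $m$-th bracket is the sum of the joint cumulants whose smallest index is $m$. By (15), it is bounded.

Suppose $t\ge T_{m+J}$. Replacing $t$ by $T_{m+J}$ changes the bracket by at most $CJ^22^{-cJ}$. To see this, use (15) for the terms with an index above $m+J/2$, and (14) for the others. We take $J=\lceil K_0\ln(1/a)\rceil$, with an absolute constant $K_0$ so large that this error is $O(a^3)$ and $2^{-J}\le a$.

A number of brackets depending only on $a$ may be ignored, since $t\ge t_0(\varepsilon)$. It therefore suffices to evaluate the bracket for $t=T_{m+J}$ and $m\to\infty$ at fixed $a$.

Let $s\in\{T_m,T_{m+1}\}$, $W=W^s_t$ and $M_n=\mathbb E(W-1)^n$. By inclusion-exclusion, $M_n$ is the sum of the diagrams in which every replica collides. Choose an absolute $\delta$ with $2^{J\delta}\le Ca^{-1/10}$. By Lemma 1(b), the diagrams with at least $k$ blocks contribute $O(a^{k-1/10})$. Thus

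$$M_2=O(a^{0.9}),\qquad M_3=O(a^{1.9}),\qquad M_4=3M_2^2+O(a^{2.9}),\qquad M_6=O(a^{2.9}).$$

For $M_4$, the diagrams built from just two complementary pairs add up to $3M_2^2$, and all others have at least three blocks.

On $\{W\ge\frac12\}$, expand $(\ln W)^k$ to fourth order in $W-1$. The remainder has mean at most $CM_6^{5/6}=O(a^{12/5})$. The event $\{W<\frac12\}$ has probability at most $64M_6$, and $\|\ln W\|_p\le C_pJ$ by Proposition 4. By Hölder's inequality, this event also contributes $O(a^{12/5})$. Up to errors of this size,

$$\mathbb E\ln W=-\tfrac12M_2+\tfrac13M_3-\tfrac14M_4,\quad\mathbb E\ln^2W=M_2-M_3+\tfrac{11}{12}M_4,\quad\mathbb E\ln^3W=M_3-\tfrac32M_4 .$$

With $\tau=M_3-3M_2^2$, and to the same accuracy,

$$\mathcal C_1=-\tfrac12\ln(1+M_2)+\tfrac13\tau,\qquad\mathcal C_2=\ln(1+M_2)-\tau,\qquad\mathcal C_3=\tau.\tag{17}$$

### Two replicas

We have $M_2=\int_s^t\varphi(r)\,dr$, where $\varphi(r)=f(r)\Phi(t-r)\le Ca/r$.

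The stable local limit theorem gives $f(r)\sim aQ(r)/r$. The renewal theorem for a tail varying regularly with index $-a$ [19] gives

$$\Phi(r)Q(r)\to\frac{\sin\pi a}{\pi a}=1+O(a^2).$$

Hence, for large $m$,

$$\varphi(r)=\frac ar\Big(\frac{t-r}r\Big)^a\big(1+O(a^2)\big),\tag{18}$$

except in a region near $r=t$ whose contribution vanishes as $m\to\infty$.

Integrating gives $1+M_2=(t/s)^a(1+O(a^2))$ for $s\in[T_m,T_{m+1}]$. Since $s/t\le2a$, it follows that $-\partial_s\ln(1+M_2)=(a/s)(1+O(a^2))$. Therefore

$$\ln(1+M_2)\Big|_{s=T_m}-\ln(1+M_2)\Big|_{s=T_{m+1}}=a\ln2+O(a^3).\tag{19}$$

### Three replicas

Up to $O(a^{2.9})$, $M_3$ consists of six equal diagrams with two blocks. Let $U(dv,z)$ be the weight of a block of duration $v$ and displacement $z$. Its mass on durations up to $v$ is $\beta^2\Phi(v)$. Put $\pi_r(y)=p_r(y)^2/p_{2r}(0)$, a probability distribution. Each of the six diagrams equals $\int_s^t\Gamma(r)\,dr$, where

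$$\Gamma(r)=p_{2r}(0)\int_{v\le t-r}\sum_zU(dv,z)\,G(v,z),$$

$$G(v,z)=\sum_y\pi_r(y)\int_{r+v}^t\beta^2p_{2r'-r-v}(y+z)\,\Phi(t-r')\,dr' .$$

Here $r$ and $r'$ are the starting times of the two blocks. We need only $r\in[T_m,T_{m+1}]$.

We first show that the first block may be shrunk to a point. By (3) and (4), $0\le G\le CaJ$, and for $v\le r$,

$$|G(v,z)-G(0,0)|\le Ca\big[v/r+(|z|^\alpha/r)^\theta\big].$$

The bracket is subadditive over the bubbles which make up a block. Its $U$-integral over $v\le r$ is therefore at most

$$\beta^2\Phi(r)^2\int_0^r\beta^2\sum_zp_v(z)^2\big[v/r+(|z|^\alpha/r)^\theta\big]dv\le Ca\,\beta^2\Phi(r).$$

The remaining durations $r<v\le t-r$ have mass $\beta^2\Phi(r)\,O(aJ)$ for large $m$, by the regular variation of $\Phi$. As $f(r)\Phi(r)\le Ca/r$, we conclude that

$$\Gamma(r)=\varphi(r)\,G(0,0)+O(a^3J^2/r).$$

On the other hand, $3M_2^2=6\int_s^tdr\,\varphi(r)\int_r^t\varphi(r')\,dr'$. Subtracting, we obtain

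$$\tau\big|_{T_m}-\tau\big|_{T_{m+1}}=6\int_{T_m}^{T_{m+1}}\!\!dr\,\varphi(r)\int_r^t\!dr'\,\varphi(r')\Big[\frac{\sum_y\pi_r(y)p_{2r'-r}(y)}{p_{2r'}(0)}-1\Big]+O(a^{2.9}).\tag{20}$$

By the local limit theorem, the square bracket converges uniformly, as $m\to\infty$, to $\Theta_\alpha(r'/r)$. In Fourier variables,

$$1+\Theta_\alpha(u)=\frac{\iint\exp\big(-|k|^\alpha-|k-u^{-1/\alpha}l|^\alpha-(2-u^{-1})|l|^\alpha\big)\,d^dk\,d^dl}{\big(\int e^{-2|k|^\alpha}d^dk\big)^2}.$$

The $\alpha$-derivative of this expression is bounded uniformly in $u\ge1$. Hence $\Theta_\alpha=\Theta_d+O(a)$.

For $\alpha=d=2$ the kernel is Gaussian, and $\pi_r$ becomes the heat kernel at time $r/2$. For $\alpha=d=1$ it is the Cauchy kernel, and $\pi_1$ has Fourier transform $(1+|k|)e^{-|k|}$. These give

$$\Theta_2(u)=\frac1{4u-1},\qquad\Theta_1(u)=\frac1{2u},\qquad\int_1^\infty\Theta_d(u)\,\frac{du}u=\kappa .$$

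By (18), the inner integral in (20) equals $a\kappa+O(a^2J^2)$, and $\varphi(r)=(a/r)(1+O(aJ))$. Therefore

$$\tau\big|_{T_m}-\tau\big|_{T_{m+1}}=6\kappa a^2\ln2+O(a^{2.9}).\tag{21}$$

Insert (19) and (21) into (17). For $k=1,2,3$, the brackets in (16) equal $\ln2$ times

$$-\tfrac12a+2\kappa a^2,\qquad a-6\kappa a^2,\qquad6\kappa a^2,$$

respectively, up to $O(a^{12/5})$. There are $\ln t/\ln2+O(1)$ brackets, and $a=\varepsilon/2$. This proves (i).

## VII. Analysis of the height correlations

### The dynamic exponent

Define $k$ by $2^k\le1+|x|^\alpha<2^{k+1}$. We compare $\xi_m(t,x)$ with $\xi_m(t,0)$, after truncating both at time $T_{m+j}$ by (14).

For $m>k$, the two initial profiles are close. By (5), the corresponding partition functions differ in $L^1$ by at most $C2^{-(m-k)/2}$. By (9) and Proposition 3, their logarithms differ in $L^2$ by at most $C2^{-c(m-k)+Cj}$. Taking for $j$ a small multiple of $m-k$, we get

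$$\|\xi_m(t,x)-\xi_m(t,0)\|_2\le C2^{-c(m-k)}\qquad(m\ge k).\tag{22}$$

For $m<k$, switch off the noise outside the open ball of radius $|x|/2$ around the starting point. This replaces a partition function by its conditional expectation, so its negative moments do not increase. The change in $L^1$ is at most twice the exit probability, which is at most $C2^{m+j-k}$ by (3).

Use (9) again, with $j$ a small multiple of $k-m$. Then $\xi_m(t,x)$ and $\xi_m(t,0)$ lie within $C2^{-c(k-m)}$ in $L^2$ of functions of the noise in two disjoint balls. Together with (15), this gives for $m,m'<k$

$$\big|\operatorname{Cov}\big(\xi_m(t,x),\xi_{m'}(t,0)\big)\big|\le C\min\big\{2^{-c|m-m'|},\,2^{-c(k-\max\{m,m'\})}\big\}.\tag{23}$$

The sum of the right side over $m,m'<k$ is bounded uniformly in $k$.

Put $\Sigma(x)=\sum_{m<k}\xi_m(t,x)$ and write

$$\ln W^0_t(x)-\ln W^0_t(0)=\Sigma(x)-\Sigma(0)+\mathcal R .$$

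The remainder $\mathcal R$ is bounded in $L^2$ by (22). Its covariance with either $\Sigma$ is bounded by (15). The covariance of $\Sigma(x)$ and $\Sigma(0)$ is bounded by (23). The height difference has mean zero, so its second moment is $2\operatorname{Var}\Sigma(0)+O(1)$.

Finally, replace $t$ by $\min\{t,|x|^\alpha\}$ in $\Sigma(0)$. By Proposition 4 and (15), each covariance changes by at most the right side of (23). At this time, the only term of (12) missing from $\Sigma(0)$ is $\xi_k$, which changes the variance by $O(1)$. Hence $\operatorname{Var}\Sigma(0)=\sigma^2(\min\{t,|x|^\alpha\})+O(1)$. This proves (ii).

### The Gaussian limit

By (12), a fixed linear combination of the centred heights is a sum of $n\asymp\ln t$ centred terms, indexed by $m$ and bounded in $L^4$. Truncate them as in (14), with $j=\lceil C\ln n\rceil$. The total error tends to zero in $L^2$, and terms at distance at least $j$ become independent.

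Divide the indices into groups of length $\lfloor n^{1/4}\rfloor$, separated by gaps of length $j$. The gaps together have variance $O(n^{3/4}j^2)=o(n)$. The group sums are independent, and their fourth moments add up to $O(n^{7/4})=o(n^2)$. Lyapunov's central limit theorem and the Cramér-Wold device give the multi-point statement of (iii). The one-point statement follows because $\sigma^2(t)\asymp\ln t$.

### The location of the transition

For $\beta<\beta_*$, the density $f$ has total mass less than $1$. The martingale $W^0_t$ is then bounded in $L^2$. Its limit has mean $1$, and is almost surely positive by Kolmogorov's zero-one law, as in [20].

At $\beta_*$, statement (i) and Chebyshev's inequality give $h\to-\infty$ in probability. Hence $\mathbb E\sqrt{W^0_t}\to0$.

For $\beta>\beta_*$, split the noise into two independent parts, one of which has strength $\beta_*$. Averaging over the other part returns the critical partition function. By Jensen's inequality, $\mathbb E\sqrt{W^0_t}$ is at most its value at $\beta_*$, and so it also tends to zero. This proves (iv). ∎

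## VIII. Conclusions

We have analysed the KPZ roughening transition at fixed small $\varepsilon$, in a lattice model of spectral dimension $2+\varepsilon$. The perturbative statement that $\chi$ vanishes and $z$ is not renormalized holds without any remainder. The critical interface is nevertheless rough: its height is logarithmically correlated, with a crossover at $t\sim|x|^\alpha$.

The 2-loop term cancels in the exponents but survives in the amplitudes. It lowers the variance and produces a third cumulant of order $\varepsilon^2\ln t$. The fluctuations on a single scale are thus not Gaussian, although their sum over many scales is.

Three limitations should be stated.

- The threshold $\varepsilon_0$ is not explicit, and the proof uses long jumps. It does not cover the nearest-neighbour equation in $d=3$, where the critical behaviour is different [8,9].
- We have confined $\sigma^2(t)/\ln t$ to a window of width $O(\varepsilon^{12/5})$, but have not shown that it converges.
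- The exponents of the strong-coupling phase are not addressed.
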